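# Exact policy synthesis is undecidable for discounted LTL, one-counter MDPs and solvency games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alur et al. showed that optimal policies for discounted LTL can be computed in finite Markov decision processes (MDPs) when all discount factors are equal, and left the general case open. We prove that any two distinct discount factors make the problem unsolvable, already for $\mathbf F_\lambda p\wedge\mathbf F_\mu q$. There is even a single MDP and formula for which optimal policies exist but none is computable.

The same construction shows that the threshold problem for termination in one-counter MDPs, open since 2010, is undecidable. So are several other problems on weighted MDPs that were known to be Positivity-hard. Undecidability persists in solvency games, which have no control states. The main tool is a simulation of Turing machines by value iteration in which the accumulated offset telescopes.

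## 1. Background and results

MDPs are finite and fully observable, and have rational transition probabilities. Policies may use history and randomization.

### What was known

**Discounted LTL** [2] gives each infinite word a value in $[0,1]$. Propositions have value 0 or 1, conjunction is minimum, disjunction is maximum, and
$$[\![\mathbf F_\lambda\varphi,\rho]\!]=\sup_{i\ge0}\lambda^i[\![\varphi,\rho_{i:\infty}]\!].$$
We need no other operators. An optimal policy maximizes the expected value. Alur et al. [1] compute optimal policies when the formula has one discount factor. With several factors, they show that approximation is possible and that optimality may require infinite memory. They leave the decidability of synthesis open.

**Weighted MDPs** have integer weights on transitions. A run *terminates* when its accumulated weight first becomes negative. With weights in $\{-1,0,1\}$ this is a *one-counter MDP*. Brázdil et al. [5] asked whether one can decide if the optimal termination probability exceeds a given rational. That probability can be approximated to any precision [6]. Piribauer and Baier [9] proved that this problem and several related ones are at least as hard as Positivity for linear recurrence sequences. They note that they know of no natural undecidable problem for finite MDPs with one weight function and one objective.

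**A solvency game** [4] is a finite set of *bets*, each a finitely supported rational distribution on $\mathbb Z$. A gambler repeatedly chooses a bet and adds its outcome to her fortune. She minimizes the probability of *ruin*, meaning a fortune $\le0$. Guilmant et al. [7] recently showed that optimal strategies can be aperiodic, and that the optimal strategy is computable if it is unique.

**Value iteration.** Finding an optimal action for a given binary horizon is EXPTIME-complete [3]. Varonka and Watanabe [10] study whether the iterates of a Bellman operator reach a given vector. They prove decidability in dimension two and in further special cases.

### What is new

Put $\operatorname{ans}(e)=1$ if the $e$-th Turing machine outputs 0 on input $e$. Put $\operatorname{ans}(e)=-1$ if it outputs 1, and $\operatorname{ans}(e)=0$ otherwise. The sets $E_\pm=\operatorname{ans}^{-1}(\pm1)$ are $\Sigma_1$-complete, and no decidable set separates them.

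Call an optimal value **sign-undecidable** if from $e$ one can compute an instance and a rational $\vartheta$ such that $\operatorname{sgn}(\text{value}-\vartheta)$ equals $\operatorname{ans}(e)$ for all $e$, or equals $-\operatorname{ans}(e)$ for all $e$. Each of the comparisons $<,\le,=,\ge,>$ with a rational threshold is then undecidable. All our instances have optimal policies.

**Theorem 1 (discounted LTL).** Fix any rationals $0<\lambda<\mu<1$.

- (a) No algorithm, given a labelled MDP, outputs an optimal first action for $\mathbf F_\lambda p\wedge\mathbf F_\mu q$.
- (b) The optimal value is sign-undecidable for each of the formulas
$$\varphi(p,q)=\mathbf F_\lambda(p\wedge\mathbf F_\mu q)\wedge\mathbf F_\mu(p\wedge\mathbf F_\lambda q)\qquad\text{and}\qquad\mathbf F_{\mu^2}p\wedge\mathbf F_\mu q.$$
- (c) There are an MDP and a formula with discount factors $\lambda,\mu$ for which optimal policies exist but none is computable.

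With [1, Corollary 1], this gives a dichotomy. **For formulas with discount factors from a set $\Lambda\subseteq(0,1)\cap\mathbb Q$, policy synthesis is algorithmically solvable if and only if $|\Lambda|\le1$.**

Write $W$ for the weight accumulated before an absorbing goal state is reached.

**Theorem 2 (one counter or one weight).** The following are sign-undecidable:

- (a) the maximal and minimal termination probability of a one-counter MDP, with $\vartheta=1/2$, and hence the optimal probability of the energy objective (never terminating);
- (b) the maximal and minimal probability that $W<0$;
- (c) the maximal and minimal expected termination time of a one-counter MDP that terminates almost surely under every policy;
- (d) the maximal partial expectation $\mathbb E[W\mathbf 1_{\rm goal}]$ and the maximal conditional expectation $\mathbb E[W\mid\text{goal}]$;
- (e) the maximal conditional value-at-risk of $W$ at level $1/2$, that is, the mean of the lower half of its distribution.

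**Theorem 3 (solvency games).**

- (a) The minimal ruin probability is sign-undecidable. Moreover, no algorithm outputs an optimal bet for a given game and fortune. Both statements hold with a fixed number of bets and a fixed range of gains.
- (b) Nevertheless, every solvency game has a computable optimal strategy.

**Theorem 4 (value iteration).** The following are undecidable:

- (a) whether there are a policy and a time $n$ such that an MDP is in a given target set at time $n$ with probability greater than $1/2$;
- (b) the problem of [10]: given the Bellman operator $\Psi$ for maximal reachability in an MDP without end components, and rational vectors $x,x'$, whether $\Psi^nx=x'$ for some $n$.

### The idea

Bellman operators are monotone, so they can simulate subtraction only relative to a common offset. Balaji et al. [3] use such an offset, crediting Allender, Krebs and McKenzie. The offset depends on the whole simulated computation. This is harmless when comparing two states, but it obstructs comparison with a rational threshold.

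We arrange for the increments of the offset to be differences of a quadratic potential. Its discounted sum is then known in advance, whatever the machine does. The model for this step is the classical identity $\sum_{n\ge0}4^{-n}\operatorname{dist}(2^nx,\mathbb Z)=2x(1-x)$ on $[0,1]$, which Yarotsky [11] used for neural networks. Encoding a tape as a number is standard [8], and the waiting phase in Section 3 follows [9].

## 2. Value iteration with a known offset

For an MDP with state set $S$, let
$$(\Phi v)(s)=\max_a\sum_{s'}P(s,a,s')\,v(s').$$
Then $(\Phi^nv)(s)$ is the largest expectation of $v$ after exactly $n$ steps from $s$. For $\alpha\ge0$ and a constant $\beta$, we have $\Phi(\alpha v+\beta)=\alpha\Phi v+\beta$.

### A queue that never shrinks

A *queue machine* has a finite state set $Q$ and a queue over $\{+1,-1\}$. In state $q$ it removes the first letter $\sigma$, moves to state $\operatorname{next}(q,\sigma)$, and appends a **nonempty** word $\omega(q,\sigma)$.

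**Lemma 5.** There is a queue machine with absorbing states $h_+,h_-$ that, started with queue $(+1)^e(-1)$, reaches $h_\pm$ if and only if $\operatorname{ans}(e)=\pm1$. When it does, its queue contains only the letter $-1$.

*Proof.* An ordinary deterministic queue automaton has any finite alphabet and may append the empty word. It simulates a Turing machine by rotating the tape through its queue. Take one that, on input $a^e\#$, runs forever if $\operatorname{ans}(e)=0$, and otherwise empties its queue and stops in the appropriate state $h_\pm$.

Encode its $j$-th letter, $j\ge1$, as $(+1)^j(-1)$. Treat a $-1$ that is not preceded by $+1$ as padding. Our machine first translates its input: it appends the code of $a$ for each $+1$ and the code of $\#$ for the $-1$. Afterwards it decodes letters in its finite control and skips padding. On completing a letter, it simulates one step and appends the codes of the output letters. In every step, including steps in $h_\pm$, it also appends one padding symbol. ∎

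Fix this machine and put $K=|Q|$.

### Switched linear systems as Bellman operators

For a finite set $I$, a number $z$ and a vector $y\in\mathbb R^I$, let $[z,y]$ be the vector on $I\times\{\pm1\}$ whose entry at $(i,\xi)$ is $z+\xi y_i$.

**Lemma 6.** Let $\rho\le1/2$. For $\sigma=\pm1$, let $B_\sigma$ be a rational $I\times I$ matrix whose rows have $\ell_1$-norm at most $\rho$, and let $G_\sigma$ be a rational row vector of $\ell_1$-norm at most $1/2$. There is an MDP with states $I\times\{\pm1\}$ and actions $\pm1$ in which action $\sigma$ at state $(i,\xi)$ gives $[z,y]$ the expectation
$$z+G_\sigma y+\xi(B_\sigma y)_i.\tag{1}$$
Consequently,
$$\Phi[z,y]=[z+G_\sigma y,\ B_\sigma y]\quad\text{whenever}\quad(G_\sigma-G_{-\sigma})y\ge2\rho\|y\|_\infty.\tag{2}$$

*Proof.* Let $\ell$ be $G_\sigma$ plus $\xi$ times row $i$ of $B_\sigma$, so that $\|\ell\|_1\le1$. Under action $\sigma$, move from $(i,\xi)$ to $(j,\xi')$ with probability
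$$\max(\xi'\ell_j,0)+\frac{1-\|\ell\|_1}{2|I|}.$$
These numbers sum to 1 and give the expectation $z+\ell y$, which is (1). The last term of (1) has absolute value at most $\rho\|y\|_\infty$. Under the condition in (2), action $\sigma$ is therefore optimal in every state. ∎

### Registers

Fix a rational $0<b\le1/100$. For a nonempty word $u=u_0u_1\cdots$ over $\{\pm1\}$, put $\langle u\rangle=\sum_iu_ib^i$. Then $|\langle u\rangle|\le2$ and $u_0\langle u\rangle\ge1/2$.

Represent a queue $u$ by $x=\langle u\rangle$ and $d=b^{|u|-1}\in(0,1]$. For a step that reads $\sigma$ in state $q$, put
$$w=\langle\omega(q,\sigma)\rangle,\qquad k=b^{|\omega(q,\sigma)|-1}.$$
We have $k\le1$ because the appended word is nonempty. After the step,
$$x'=\frac{x-\sigma}{b}+wd,\qquad d'=kd,\qquad x'd'=k\Big(\frac{xd-\sigma d}{b}+wd^2\Big),\qquad d'^2=k^2d^2.\tag{3}$$
Thus, for fixed $q$ and $\sigma$, the five monomials $1,x,d,xd,d^2$ are transformed linearly.

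Let $q_n,\sigma_n,x_n,d_n$ be the state, first letter and queue representation at time $n$. Define a vector $y_n$ of registers as follows.

- For each $q\in Q$ and each of the five monomials $M$, put $y_n(q,M)=\mathbf 1[q_n=q]\,M(x_n,d_n)$.
- Put $y_0({\rm out})=0$ and $y_{n+1}({\rm out})=y_n(h_+,1)-y_n(h_-,1)$.

The output register is 0 up to the time the machine reaches $h_\pm$, and is $\operatorname{ans}(e)$ afterwards. Also $\|y_n\|_\infty\le2$.

Define a matrix $A_\sigma$, independent of $e$, as follows. Its row $(q',M)$ is the sum, over all $q$ with $\operatorname{next}(q,\sigma)=q'$, of the linear update of $M$ applied to the registers $(q,\cdot)$. Its output row is the one just given. Then
$$y_{n+1}=A_{\sigma_n}y_n,$$
and every row has $\ell_1$-norm at most $K(2/b+2)\le3K/b$.

Squaring $bx'=x-\sigma+bwd$ gives the key identity
$$x^2-b^2x'^2=2\sigma x-1-2bw(xd-\sigma d)-b^2w^2d^2.\tag{4}$$
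Although $x^2$ is not a register, the right side is linear in the five monomials. Apply it to the registers $(q,\cdot)$ and sum over $q$. This defines a row vector $H_\sigma$ with $\|H_\sigma\|_1\le K(3+8b+4b^2)\le4K$ and
$$H_{\sigma_n}y_n=x_n^2-b^2x_{n+1}^2.\tag{5}$$
For either $\sigma$, we have $|H_\sigma y_n-(2\sigma x_n-1)|\le12b+4b^2\le13b$. Hence
$$(H_{\sigma_n}-H_{-\sigma_n})y_n\ge4\sigma_nx_n-26b\ge1.\tag{6}$$

### The core construction

**Proposition 7.** There is a finite set $S$, with distinguished elements $s_+,s_-$, such that the following holds. For every rational $c\in(0,1]$ there are an MDP $N_c$ on $S$ and a computable map from $e$ to a rational vector $v_e\in[-1,1]^S$, such that the vectors $V_n=\Phi^nv_e$ satisfy:

1. The sign of $V_n(s_+)-V_n(s_-)$ is always 0 or $\operatorname{ans}(e)$, and it is $\operatorname{ans}(e)$ for all large $n$.
2. If $c<1$, then $\sum_{n\ge0}c^nV_n(s_\pm)$ has sign $\pm\operatorname{ans}(e)$.
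3. If $c=1$, then $V_n(s_+)>0$ for some $n$ if and only if $\operatorname{ans}(e)=1$.

*Proof.* Put
$$b=\frac c{100K^2},\qquad\varepsilon=\frac{b^2}c,\qquad\kappa=\frac1{8K},\qquad\rho=\frac{3K\varepsilon}b=\frac3{100K}.$$
Let $N_c$ be the MDP of Lemma 6 for $B_\sigma=\varepsilon A_\sigma$ and $G_\sigma=\kappa H_\sigma$. Its state set does not depend on $c$. Put
$$s_\pm=({\rm out},\pm1),\qquad z_0=-c\kappa x_0^2,\qquad v_e=\tfrac13[z_0,y_0].$$
Since $|z_0|\le1/2$, the vector $v_e$ lies in $[-1,1]^S$.

By (6) and $\kappa\ge4\rho$, the condition in (2) holds for $y=\varepsilon^ny_n$ and $\sigma=\sigma_n$. Induction and (5) give
$$3V_n=[z_n,\varepsilon^ny_n],\qquad z_{n+1}=z_n+\kappa\varepsilon^n(x_n^2-b^2x_{n+1}^2).$$
In particular, $3V_n(s_\pm)=z_n\pm\varepsilon^ny_n({\rm out})$. This proves item 1.

Since $c\varepsilon=b^2$, the weighted increments telescope:
$$c^n(z_{n+1}-z_n)=\kappa\big(b^{2n}x_n^2-b^{2n+2}x_{n+1}^2\big).\tag{7}$$
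The sequence $z_n$ is bounded, because $\varepsilon<1$. For $c<1$ we obtain
$$(1-c)\sum_{n\ge0}c^nz_n=z_0+c\sum_{n\ge0}c^n(z_{n+1}-z_n)=z_0+c\kappa x_0^2=0.$$
Hence $3\sum_nc^nV_n(s_\pm)=\pm\sum_nb^{2n}y_n({\rm out})$, which proves item 2.

For $c=1$, equation (7) gives $z_n=-\kappa\varepsilon^nx_n^2$. Thus $3V_n(s_+)=\varepsilon^n(y_n({\rm out})-\kappa x_n^2)$. Since $0<\kappa x_n^2\le1/2$, item 3 follows. ∎

### Proof of Theorem 4

(a) Take $N_1$ and attach a bit to the state. On entering $s$, set the bit to 1 with probability $(1+v_e(s))/2$. The target is the set of states with bit 1. Start in $s_+$ with bit 0. For $n\ge1$, the maximal target probability at time $n$ is $(1+V_n(s_+))/2$. Apply Proposition 7(3).

(b) Modify the construction for $c=1$. When the queue contains only $-1$, we have $x=-(1-bd)/(1-b)$, so
$$x^2=\frac{1-2bd+b^2d^2}{(1-b)^2}.$$
This is a linear form in the five monomials, of norm at most 4. Use it as the $(h_\pm,\cdot)$ part of both vectors $H_\sigma$. Also set the columns $(h_\pm,\cdot)$ of both matrices $A_\sigma$ to zero.

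Nothing changes until the machine reaches $h_\pm$, and until then $V_n\ne0$. If it first reaches $h_\pm$ at time $n$, then $A_\sigma y_n=0$ and $H_\sigma y_n=x_n^2$ for both $\sigma$. Since $z_n=-\kappa\varepsilon^nx_n^2$, formula (1) gives $V_{n+1}=0$. So some $V_n$ is zero if and only if $\operatorname{ans}(e)\ne0$.

Now halve all transition probabilities, and let every action lead to a target sink and to a failure sink with probability $1/4$ each. There are no end components outside the sinks. The reachability operator is $\Psi x=\frac12\Phi x+\frac14$, and
$$\Psi^n\big(\tfrac{1+v_e}2\big)=\tfrac12+2^{-n-1}V_n.$$
This reaches the constant vector $1/2$ if and only if $\operatorname{ans}(e)\ne0$. ∎

## 3. Random deadlines

Given an MDP $N$ and a state $s$, the *frame* around $(N,s)$ is the following process.

1. A waiting state repeats a self-loop with probability $1/2$. Let $n$ be the number of repetitions.
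2. A fixed deterministic path leads to $s$.
3. After each choice of action, a fresh fair coin decides whether to perform the corresponding transition of $N$ or to exit. Let $t$ be the number of transitions performed, and let $u$ be the state from which the process exits.

Under every policy, the pair $(n,t)$ has probability $2^{-n-t-2}$.

**Lemma 8.** Suppose that, given the history up to the exit, the maximal expected payoff is
$$f(n,t)+g(n)\,\mathbf 1[t=\tau(n)]\,v(u).$$
Here $\mathbb E|f|<\infty$, the function $g$ is bounded and nonnegative, $\tau:\mathbb N\to\mathbb N$, and $v$ is a real vector. Then the optimal value is attained and equals
$$\mathbb Ef+\sum_{n\ge0}2^{-n-\tau(n)-2}g(n)\,(\Phi^{\tau(n)}v)(s).$$

*Proof.* The term $\mathbb Ef$ does not depend on the policy. The coins are independent of the randomness in $N$. Conditioned on $(n,t)$, the $t$ transitions therefore form a run of $N$ under some policy, so $\mathbb E[v(u)\mid n,t]\le(\Phi^tv)(s)$. The policy that counts $n$ and then plays optimally for horizon $\tau(n)$ gives equality whenever $t=\tau(n)$. ∎

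In the *standard exit*, the process moves from $u$ to one of two gadgets, called $+$ and $-$, with probabilities $(1\pm v_e(u))/2$. If the gadgets give expected payoffs $X_\pm(n,t)$, the expected payoff at the exit is
$$\tfrac12(X_++X_-)+\tfrac12(X_+-X_-)\,v_e(u).$$

**Corollary 9.** Suppose that $X_+-X_-=C\gamma^n\mathbf 1[t=n]$, with $C\ne0$ and rational $\gamma\in(0,1]$. Suppose also that $\vartheta=\frac12\mathbb E(X_++X_-)$ is rational. Then the maximal and minimal expected payoffs are sign-undecidable, with threshold $\vartheta$.

*Proof.* By negating the payoff and swapping the gadgets as needed, we may assume that we maximize and that $C>0$. Use the frame around $(N_c,s_+)$ with $c=\gamma/4$. By Lemma 8, the value is $\vartheta+\frac C8\sum_nc^nV_n(s_+)$. Apply Proposition 7(2). ∎

In every use of the corollary, consider the three regions $t<n$, $t=n$ and $t>n$. On each region, $X_\pm$ will be an affine function of $(n,t)$ or a multiple of some $r_1^nr_2^t$, with all constants rational. Thus $\vartheta$ is a finite combination of convergent geometric series and their derivatives at rational points, and is rational.

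## 4. Discounted LTL: proof of Theorem 1

For rationals $0<\alpha<\beta\le1$ and real $k$, define
$$\chi(k)=\min(\alpha^k,\beta^k),\qquad D(k)=(\alpha+\beta)\chi(k)-\chi(k+1)-\alpha\beta\,\chi(k-1).$$
We have $\chi(k)=\alpha^k$ for $k\ge0$ and $\chi(k)=\beta^k$ for $k\le0$. Substitution gives
$$D(k)=\begin{cases}0&|k|\ge1,\\ \alpha\beta(\alpha^{k-1}-\beta^{k-1})&0\le k<1,\\ \beta^{k+1}-\alpha^{k+1}&-1<k\le0.\end{cases}$$
In particular, $D$ is positive on $(-1,1)$, and $D(0)=\beta-\alpha$.

Put a start state at position 0, before the waiting state. Let the path from the waiting state to $s$ have three intermediate states, and label the last one $p$. Then $p$ holds only at position $a=n+4$, and the exit gadget is entered at position $a+t+2$.

A gadget either never shows $q$, or shows it exactly once, $2+j$ steps after entry:

- Gadget $+$ uses $j=0$ with probability $(\alpha+\beta)/2$.
- Gadget $-$ uses $j=1$ with probability $1/2$, and $j=-1$ with probability $\alpha\beta/2$.

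With the remaining probability $q$ never holds, and the formulas in (a) and (b) have value 0. All runs through a gadget end in an unlabelled sink.

### Part (b)

If $q$ occurs, it does so $a'=t+4+j$ steps after $p$. Thus $a'-a=t-n+j$. The two formulas have the values
$$\min(\lambda^a\mu^{a'},\mu^a\lambda^{a'})\qquad\text{and}\qquad\min(\mu^{2a},\mu^{a+a'}).$$
Both equal $\gamma^a\chi(t-n+j)$, with $(\alpha,\beta,\gamma)=(\lambda,\mu,\lambda\mu)$ in the first case and $(\mu,1,\mu^2)$ in the second. Therefore
$$X_+-X_-=\tfrac12\gamma^{n+4}D(t-n)=\tfrac12(\beta-\alpha)\gamma^{n+4}\,\mathbf 1[t=n].$$
Corollary 9 applies. ∎

### Part (a)

Take $(\alpha,\beta)=(\mu,1)$ and write $\lambda=\mu^{1+\theta}$, where $\theta>0$ is real. Give the start state two actions, leading to the frames around $(N_1,s_+)$ and $(N_1,s_-)$. Subdivide each transition of $N_1$ so that it takes two time steps.

Now $q$ occurs at position $a+2t+4+j$, if at all. The formula then has value $\lambda^a\chi(2t+4-\theta a+j)$. Hence
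$$X_+-X_-=\tfrac12\lambda^aD(2t+4-\theta a).$$
For each $n$, this is nonnegative and is positive for at most one $t$. So it has the form $2g(n)\mathbf 1[t=\tau(n)]$ with $g$ bounded and nonnegative.

For large $a$, such a $t$ exists unless $\theta a$ is an odd integer. That cannot hold for both $a$ and $2a$. Thus $g(n)>0$ for infinitely many $n$, and $\tau(n)\to\infty$ along these $n$.

By Lemma 8, the optimal values after the two first actions differ by
$$\sum_n2^{-n-\tau(n)-2}g(n)\big(V_{\tau(n)}(s_+)-V_{\tau(n)}(s_-)\big).$$
By Proposition 7(1), this has sign $\operatorname{ans}(e)$. An algorithm that outputs an optimal first action would therefore separate $E_+$ from $E_-$. ∎

### Part (c)

We move the input $e$ from the transition probabilities into the history.

Choose $L\ge1$ such that $b=(\lambda/\mu)^L\le1/100$. With this $b$, keep only the output register and the registers for the monomials $1,x,d$. By (3), these are closed under the update. Apply Lemma 6 with
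$$B_\sigma=\frac b{24K^2}A_\sigma,\qquad G_\sigma y=\frac\sigma{2K}\sum_qy(q,x),\qquad\rho=\frac1{8K}.$$
The condition in (2) holds along the computation, since
$$(G_{\sigma_n}-G_{-\sigma_n})y_n=\sigma_nx_n/K\ge4\rho.$$
We obtain an MDP $N'$, independent of $e$, in which the vectors $\Phi^n[0,y_0]$ satisfy Proposition 7(1).

On input $e$ we have $x_0=(1-b^e)/(1-b)-b^e$ and $d_0=b^e$. So $y_0$ is an affine function of $b^e$. Hence there are $\eta>0$ and rational vectors $v^1,v^2$ with entries in $[-1,1]$, all independent of $e$, such that
$$v^1+b^{e+1}v^2=\eta\,[0,y_0].\tag{8}$$

Our MDP first repeats a path of $L$ steps, stopping after each repetition with probability $1/2$. It thereby arrives at a start state, labelled $r$, at position $L(e+1)$ with probability $2^{-e-1}$, for each $e\ge0$. There the controller chooses between the frames around $(N',s_+)$ and $(N',s_-)$. The frames have the timing and gadgets used for $\varphi$ in part (b).

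On exit from $u$, the MDP picks $i\in\{1,2\}$ uniformly. It then enters gadget $\pm$ with probability $(1\pm v^i(u))/2$, using a proposition $q_i$ in place of $q$. The formula is
$$\mathbf F_\mu\big(r\wedge\varphi(p,q_1)\big)\ \vee\ \mathbf F_\lambda\big(r\wedge\varphi(p,q_2)\big).$$

Let $f=\frac12(X_++X_-)$ and $g(n)=\frac14(\mu-\lambda)(\lambda\mu)^{n+4}$, as in part (b). Only the $i$-th disjunct can be nonzero. Given $e,n,t,u$, the expected payoff is therefore
$$\tfrac12\mu^{L(e+1)}\Big((1+b^{e+1})f(n,t)+g(n)\,\mathbf 1[t=n]\,(v^1+b^{e+1}v^2)(u)\Big).$$
Condition on $e$. By Lemma 8, the optimal values of both frames are attained, so an optimal policy exists. By (8) and the property of $N'$, their difference has sign $\operatorname{ans}(e)$.

Every $e$ has positive probability. So for $e\in E_\pm$, every optimal policy chooses the frame around $s_\pm$ almost surely. Suppose that the action probabilities of an optimal policy could be computed to any precision from the history. Given $e$, search for a history of positive probability that reaches $r$ at position $L(e+1)$. Approximate, to within $1/3$, the probability of then choosing $s_+$. This would separate $E_+$ from $E_-$, a contradiction. ∎

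## 5. One counter or one weight: proof of Theorem 2

In the frame, give the waiting loop weight $+1$, each transition of $N$ weight $-1$, and the other transitions weight 0. The accumulated weight at the exit is $k=n-t$. For each objective we give gadgets to which Corollary 9 applies with $\gamma=1$.

**(a) and (b).** Gadget $+$ adds $-1$ and gadget $-$ adds 0. Both then enter the goal. The accumulated weight first rises and then falls, so a run terminates exactly when $W<0$. Thus $X_+=\mathbf 1[k\le0]$ and $X_-=\mathbf 1[k<0]$, and their difference is $\mathbf 1[k=0]$. The distribution of $k$ is symmetric, so $\vartheta=1/2$.

**(c).** Gadget $+$ produces the weights $0,-1,-1,-1,\dots$, and gadget $-$ produces $-1,0,-1,-1,\dots$. Every policy terminates almost surely. If $k<0$, termination precedes the exit. If $k>0$, both gadgets terminate after $k+2$ steps. If $k=0$, they terminate after two steps and one step, respectively. So $X_+-X_-=\mathbf 1[k=0]$.

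**(d).** Gadget $+$ adds $+1$ or $-1$ with equal probability, and gadget $-$ adds 0. The controller then chooses between the goal and a failure sink. The best choice earns the positive part of the accumulated weight, so $X_+-X_-=\frac12\mathbf 1[k=0]$. This proves the claim for partial expectations, with some rational threshold $\vartheta$.

For conditional expectations, first toss a fair coin. On tails, run the MDP just built. On heads, go to the goal with a random integer weight of mean $-\vartheta$. The maximal partial expectation is now attained and has sign $\operatorname{ans}(e)$. Under every policy, the goal is reached with probability in $[1/2,1]$. So the maximal conditional expectation has the same sign.

**(e).** Use the gadgets of (d), always ending in the goal, with payoff $\min(W,0)$. Then $X_+-X_-=-\frac12\mathbf 1[k=0]$, so the maximum of $\mathbb E\min(W,0)$ is sign-undecidable.

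Add an initial step that goes straight to the goal, with weight 0 and probability $2/3$. This divides the maximum by 3. Under every policy we now have $\Pr(W<0)\le1/3$ and $\Pr(W\le0)\ge2/3$. The lower half of the distribution thus consists of all negative outcomes and some zeros, and its mean is $2\,\mathbb E\min(W,0)$. ∎

## 6. Solvency games: proof of Theorem 3

### Part (a)

A solvency game has no control state, so we store the state in the fortune modulo a number $m$. Each bet is designed for one residue and is strictly suboptimal at all others.

**A recurrence to embed.** Put $m=|S|+4$. Number the elements of $S$ as $1,\dots,m-4$, and call the three remaining nonzero residues $a_+,a_-,a_0$. Put
$$\delta=\frac1{10m^2},\qquad\gamma=\frac\delta{4m^2},\qquad c=\gamma^2,$$
and use $N_c$. This is not circular, since $S$ does not depend on $c$. Note that $\gamma<\delta<0.01$.

Define $U_k(i)\in[1,3]$ for $k\ge0$ and $1\le i<m$. For $s\in S$, let $U_k(s)=2-V_k(s)$. Let $U_0(a_\pm)=U_0(a_0)=1$. For $k\ge1$, let
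$$U_k(a_\pm)=(1-c)\sum_{n\ge0}c^nU_{k-1+n}(s_\pm),\qquad U_k(a_0)=\min\big(U_{k-1}(a_+),U_{k-1}(a_-)\big).$$
By Proposition 7(2),
$$\operatorname{sgn}\big(U_1(a_\pm)-2\big)=\mp\operatorname{ans}(e).\tag{9}$$

For all $k\ge1$ and $1\le i<m$, these numbers satisfy
$$U_k(i)=\min_r\Big(\sum_{j=1}^{m-1}r_jU_{k-1}(j)+r_\uparrow U_{k+1}(i)\Big).\tag{10}$$
Here $r$ ranges over the *rules* of $i$, which are rational probability vectors $(r_1,\dots,r_{m-1},r_\uparrow)$ with $r_\uparrow\le c$:

- An element of $S$ has one rule for each action of $N_c$, given by its transition probabilities.
- The residue $a_\pm$ has the single rule $r_{s_\pm}=1-c$, $r_\uparrow=c$.
- The residue $a_0$ has the two rules $r_{a_+}=1$ and $r_{a_-}=1$.

**The intended ruin probability.** Define the *position* as the fortune plus $m-1$, and write it as $km+i$ with $0\le i<m$. Ruin means $k\le0$. Put
$$g_i=1-\delta i^2\quad(0\le i<m),\qquad\eta_i=\frac{\delta i^2}{U_0(i)}\quad(1\le i<m).$$
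Then $0.9\le g_i\le1$, $0<\eta_i\le0.1$ and $\eta_i/\eta_j\le3m^2$.

Let $R=1$ at negative positions. For $k\ge0$, let
$$R(km)=2^{-k},\qquad R(km+i)=2^{-k}\big(g_i+\gamma^k\eta_iU_k(i)\big)\quad(1\le i<m).$$
The choice of $\eta_i$ makes $R=1$ at all ruined positions. Moreover,
$$R(km+i)\ge2^{-k}g_i\quad(k\ge0),\qquad R(km+i)\le2^{-k}(g_i+\gamma)\quad(k\ge1).\tag{11}$$

**The bets.** The *base bet* gains $m$ with probability $2/3$ and $-m$ with probability $1/3$. For each $i\ge1$ and each rule $r$ of $i$, there is also the following bet.

| Gain | Probability |
|---|---|
| $-m+j-i$, for $1\le j<m$ | $\pi_j=\gamma r_j\eta_i/(2\eta_j)$ |
| $m$ | $\pi_\uparrow=2r_\uparrow/\gamma$ |
| $m-i$ | $\alpha$ |
| $-m-i$ | $\beta$ |

Call the last two outcomes *main*. To define their probabilities, put
$$\pi=\sum_j\pi_j+\pi_\uparrow,\qquad\zeta=2\sum_j\pi_jg_j+\tfrac12\pi_\uparrow g_i.$$
Then $\pi\le(\frac32m^2+2)\gamma\le\delta/2$ and $0\le\zeta\le2\pi\le\delta$. Let $\alpha,\beta$ solve
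$$\alpha+\beta=1-\pi,\qquad\tfrac12\alpha+2\beta=g_i-\zeta.\tag{12}$$
Since $0.89\le g_i-\zeta\le1$, we get
$$\alpha=\tfrac23\big(2-2\pi-(g_i-\zeta)\big)\ge0.6,\qquad\beta=\tfrac23\big(g_i-\zeta-\tfrac12(1-\pi)\big)>0.$$
So each bet is a rational probability distribution, computable from $e$. The number of bets and the range of gains do not depend on $e$.

**The optimality equation.** Fix a position $km+i'$ with $k\ge1$. We compare its $R$-value with the expected $R$-value after each bet.

*A bet for residue $i=i'$.* The four rows of the table lead to $(k-1)m+j$, $(k+1)m+i$, $(k+1)m$ and $(k-1)m$. By (12), the expectation is exactly
$$2^{-k}\Big(g_i+\gamma^k\eta_i\Big(\sum_jr_jU_{k-1}(j)+r_\uparrow U_{k+1}(i)\Big)\Big).$$
By (10), its minimum over the rules of $i$ is $R(km+i)$.

*A bet for residue $i$ with $1\le i<i'$.* The main outcomes lead to $(k\pm1)m+(i'-i)$. We have
$$g_ig_{i'-i}\ge g_{i'}+2\delta i(i'-i)\ge g_{i'}+2\delta.$$
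By (11) and (12), the expectation is at least
$$2^{-k}(g_i-\zeta)g_{i'-i}\ge2^{-k}(g_{i'}+\delta)>R(km+i').$$

*A bet for residue $i>i'$.* With $j=m+i'-i$, the main outcomes lead to $km+j$ and $(k-2)m+j$. There $R$ is at least $0.9\cdot2^{-k}$ and $0.9\cdot2^{-k+1}$, respectively. The second bound holds for $k=1$ too, since $R$ is then 1. By (12), $\alpha+2\beta\ge0.89+0.3$. The expectation is therefore at least
$$0.9\cdot1.19\cdot2^{-k}>2^{-k}(1+\gamma)\ge R(km+i').$$

*The base bet.* For $i'=0$, the expectation is exactly $2^{-k}$. For $i'\ge1$, it is at least $2^{-k}(g_{i'}+\frac23\gamma^{k-1}\eta_{i'})$. This exceeds $R(km+i')$, because $3\gamma<2/3$.

So at every unruined position, $R$ equals the minimum over all bets of the expected next value of $R$.

**$R$ is the minimal ruin probability.** Each bet loses money with positive probability. From any bounded set of positions, ruin therefore occurs within a bounded time with probability bounded away from 0. Hence, under every strategy, almost surely the gambler is ruined or her fortune tends to infinity.

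Since $R$ tends to 0 at infinity, its value along the play, stopped at ruin, is a bounded submartingale that converges to the indicator of ruin. So the ruin probability is at least the initial value of $R$. Equality holds if only minimizing bets are used, and it fails if the first bet is not minimizing.

**Conclusion.** By (9), the number
$$R(m+a_-)-\tfrac12\big(g_{a_-}+2\gamma\eta_{a_-}\big)$$
has sign $\operatorname{ans}(e)$. This proves sign-undecidability. At position $2m+a_0$, if $\operatorname{ans}(e)=\pm1$, the only optimal bet is the one for the rule $r_{a_\pm}=1$. An algorithm that finds optimal bets would thus separate $E_+$ from $E_-$. ∎

### Part (b)

Fix any solvency game. If some bet never loses, always playing it is optimal. So assume that every bet can lose. Let $Y_a$ be the gain of bet $a$, and let $M\ge0$ be an integer upper bound on all gains.

Let $R(w)$ now denote the minimal ruin probability at fortune $w$. For $w\ge1$ it satisfies the Bellman equation $R(w)=\min_a\mathbb ER(w+Y_a)$. Call $(w,a)$ *tight* if $a$ attains this minimum, and let $T$ be the set of tight pairs. A strategy that uses only tight pairs is optimal, because $R$ along the play is then a nonnegative martingale that equals 1 at ruin.

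Solvency games are a special case of minimizing one-counter MDPs. By the main theorem of [6], an algorithm approximates $R(w)$, given $w$, to any prescribed precision. We can therefore enumerate the pairs that are not tight. Let $T_j\supseteq T$ be the set of pairs not enumerated within $j$ steps.

For a set $T'$ of pairs, let $L_n(T')$ be the set of real vectors $(f(1),\dots,f(n+M))$ such that
$$f(w)=\mathbb Ef(w+Y_a)\quad\text{for all }(w,a)\in T'\text{ with }w\le n,$$
where $f=1$ on nonpositive arguments. The affine space $L_n(T)$ contains the restriction of $R$. Under a strategy of tight bets, the fortune almost surely leaves $[1,n]$. By optional stopping, each $f\in L_n(T)$ is determined by its last $M$ entries. Thus $\dim L_n(T)\le M$.

Let $\Delta=\limsup_n\dim L_n(T)$, and choose $n_0$ such that $\dim L_n(T)\le\Delta$ for all $n\ge n_0$. Our program has the two integers $\Delta$ and $n_0$ built in. On input $w$, it searches for $n\ge\max(w,n_0)$ and $j$ such that $L_n(T_j)$ is nonempty and has dimension $\Delta$. Each test is rational linear algebra.

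The search ends, since $\dim L_n(T)=\Delta$ for infinitely many $n$, and for each $n$ we have $L_n(T_j)=L_n(T)$ once $j$ is large. When it ends, the inclusion $L_n(T_j)\subseteq L_n(T)$ is an equality, by dimension. So $R$ satisfies all equations that define $L_n(T_j)$, and every pair $(w,a)\in T_j$ is tight. The program outputs such an $a$. ∎

By part (a), suitable constants $\Delta$ and $n_0$ cannot be computed from the game.
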